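\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Hamel paradox for arbitrary obstacles and arbitrary data\\ in the 2D exterior Navier--Stokes problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary Navier--Stokes system outside a planar obstacle, with a prescribed velocity on the boundary and the fluid at rest at infinity. We prove that this problem is solvable for every smooth obstacle and every smooth boundary datum whose flux into the obstacle exceeds $2\pi$. No smallness or symmetry is required. For each such datum we obtain a one-parameter family of solutions, all asymptotic to spiral flows of Hamel. The non-uniqueness that Hamel found for radial data on a disk therefore occurs for all data, in the full range of fluxes of his example. We then show that the threshold $2\pi$ is optimal for solutions whose vorticity keeps a sign near infinity. The proof rests on a monotonicity formula for the level curves of the vorticity, which combines the isoperimetric inequality with the conservation of angular momentum.
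\end{abstract}

\tableofcontents

\section{Introduction}

Let $K\subset\R^2$ be the closure of a bounded, simply connected domain of class $C^\infty$ which contains the origin. We write $\Omega=\R^2\setminus K$ and $\Sigma=\partial K$. Given $u^*\in C^\infty(\Sigma)$, we consider the problem
\begin{equation}\label{eq_NS}
\left\{
\begin{aligned}
(u\cdot\nabla)u+\nabla p&=\Delta u &&\text{in }\Omega,\\
\dv u&=0&&\text{in }\Omega,\\
u&=u^*&&\text{on }\Sigma,\\
u(x)&\to0&&\text{as }|x|\to\infty.
\end{aligned}
\right.
\end{equation}
The only feature of the datum that will matter is its flux
\[
2\pi\phi=-\int_\Sigma u^*\cdot n\,ds ,
\]
where $n$ points away from $K$. Thus $\phi>0$ means that fluid is sucked into the obstacle.

The solvability of \eqref{eq_NS} is an old question, which is open in general even for small data \cite[Chapter XII]{Galdi}. When $\phi=0$, the invading domains of Leray \cite{Leray} produce a solution of the first three equations with finite Dirichlet integral. This was extended to $|\phi|<1$ by A.~Russo \cite{Russo}, and to several obstacles with zero total flux by Korobkov, Pileckas and R.~Russo \cite{KPR20}. Such a solution tends to a constant vector at infinity \cite{KPR19}. The method does not say which one, because the Dirichlet integral does not control constants in the plane.

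The condition at infinity has been reached under additional assumptions. It holds for data with two axes of symmetry \cite{PR}, and in the whole plane for compactly supported forces of zero mean \cite{GKR}. Without symmetry, the known results on \eqref{eq_NS} concern the unit disk and are perturbative. Their starting point is the flow
\[
u_{ref}[\phi,\mu]=-\frac{\phi}{r}\,e_r+\frac{\mu}{r}\,e_\theta ,
\]
written in polar coordinates. Hillairet and Wittwer \cite{HW} solved \eqref{eq_NS} for data close to $u_{ref}[0,\mu]$ with $|\mu|>\sqrt{48}$, and Higaki \cite{Higaki} treated small forces when $\phi>2$. Guo and Hillairet \cite{GH} solved it for data close to $u_{ref}[\phi,\mu]$ when $\phi>3/2$, or when $0\le\phi\le3/2$ and $|\mu|>(4-\phi)\sqrt{3-2\phi}$. See also Li and Pan \cite{LP}.

Uniqueness is known to fail. Hamel \cite{Hamel} observed that the fields
\begin{equation}\label{eq_Hamel}
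u=u_{ref}[\phi,\mu]+\frac{\lambda}{2-\phi}\,r^{1-\phi}e_\theta,
\qquad
\omega:=\partial_1u_2-\partial_2u_1=\lambda r^{-\phi},
\end{equation}
solve the Navier--Stokes equations. (For $\phi=2$ the last term of $u$ is $\lambda r^{-1}\ln r\,e_\theta$.) If $\phi>1$ they all vanish at infinity, and the value of $u$ on the unit circle fixes only one combination of $\lambda$ and $\mu$. It is proved in \cite{GH} that, for $\phi>2$, this loss of uniqueness survives small perturbations of the datum. We show here that both existence and non-uniqueness hold for every obstacle and every datum with $\phi>1$.

Two quantities will label the solutions. The first is the \emph{pass level} of the vorticity,
\begin{equation}\label{eq_pass}
h(u)=\inf_\Lambda\ \sup_\Lambda\ \omega ,
\end{equation}
where $\Lambda$ ranges over the continuous paths in $\overline\Omega$ going from $\Sigma$ to infinity. It is positive if $\omega>0$ on a closed curve surrounding $K$. For \eqref{eq_Hamel} outside the unit disk, with $\lambda,\phi>0$, it equals $\lambda$. The second is the \emph{torque} on the obstacle, that is, the flux of angular momentum
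\begin{equation}\label{eq_torque}
\M(u)=\int_{|x|=r}\big(r\omega-2u_\theta-r\,u_ru_\theta\big)\,ds ,
\end{equation}
which does not depend on the large radius $r$. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $K$ and $u^*$ be arbitrary, and assume that $\phi>1$.
\begin{itemize}
\item[i)] For every $h_0>0$, problem \eqref{eq_NS} has a smooth solution with finite Dirichlet integral such that $h(u)=h_0$.
\item[ii)] There is $m_0$ such that, for every $m>m_0$, problem \eqref{eq_NS} has a smooth solution with finite Dirichlet integral such that $\M(u)=m$.
\item[iii)] The solutions obtained in i) and ii) are asymptotic to Hamel flows. For each of them there is $\lambda>0$ such that, as $r\to\infty$ and uniformly in $\theta$, we have $r^\phi\omega\to\lambda$ and
\begin{equation}\label{eq_asymp}
u=
\begin{cases}
\dfrac{\lambda}{2-\phi}\,r^{1-\phi}e_\theta+o(r^{1-\phi})&\text{if }1<\phi<2,\\[8pt]
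\lambda r^{-1}\ln r\;e_\theta+o(r^{-1}\ln r)&\text{if }\phi=2,\\[4pt]
u_{ref}[\phi,\mu]+O(r^{-1-\delta})&\text{if }\phi>2.
\end{cases}
\end{equation}
In the last case $\mu=\M(u)/(2\pi(\phi-2))$, and $\delta$ is any number in $(0,\min(1,\phi-2))$.
\end{itemize}
\end{theorem}

Applying the theorem to the mirror image of $(K,u^*)$ gives a second family, with $\lambda<0$. In particular, when $\phi>2$, every circulation $\mu$ with $|\mu|$ large enough is attained at infinity. This is a global counterpart of the family of \cite{GH}. Theorem \ref{thm_main} contains new information even for small perturbations on a disk. It gives non-uniqueness for $1<\phi\le2$, and it gives existence for $1<\phi\le3/2$ with no condition on the rotation of the datum.

Our second result explains the threshold. It shows also that a sign of the vorticity forces the fluid to be at rest at infinity.

\begin{theorem}\label{thm_sign}
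Let $\phi\in\R$. Let $(u,p)$ be a smooth solution of the first three equations in \eqref{eq_NS}, with finite Dirichlet integral, and assume that $u$ tends to a constant $u_\infty$ at infinity. If $h(u)>0$, then $\phi>1$ and $u_\infty=0$. The same conclusion holds whenever $\omega$ has no zero on some closed curve surrounding $K$.
\end{theorem}

Theorem \ref{thm_sign} suggests how to repair the method of invading domains. The value of $u$ at infinity can be lost under local convergence, but a closed curve of positive vorticity cannot, provided it stays in a bounded set. We therefore prescribe a constant vorticity $\sigma$ on a large circle and increase $\sigma$ until the pass level reaches $h_0$. The whole difficulty is to bound these approximate solutions independently of the radius. The usual energy estimate cannot do this, since Hamel flows with a fixed datum have arbitrarily large Dirichlet integral.

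We proceed in two steps. Below the pass level, the level sets $\{\omega=c\}$ far from the obstacle are closed curves. If $\A(c)$ is the area enclosed by such a curve and $\Gamma(c)$ is the circulation along it, we show that
\[
c\longmapsto(2-\phi)\,\Gamma(c)-2c\,\A(c)
\]
is nondecreasing, and that its value on the outer circle is $-\M$. This quantity is constant for Hamel flows. Its monotonicity controls the whole outer region in terms of the core enclosed by the innermost curve. In the core, a maximum principle shows that the suction cannot supply energy at leading order. The energy balance of the core is then incompatible with the monotonicity formula, unless the solution is bounded.

Several tools are borrowed from earlier work. The maximum principles for the vorticity and the head pressure are used as in Gilbarg and Weinberger \cite{GW}. The function $\gamma$ of Section \ref{sec_apriori}, and its monotonicity along the level curves of $\omega$, are due to Amick \cite{Amick}. Flux identities on level curves, and curves near the wall on which the head pressure is almost constant, are central in \cite{KPR15,KPR20}. The use of the isoperimetric inequality on level sets follows Talenti \cite{Talenti} and P.-L.~Lions \cite{Lions}. The torque plays here the part that Pohozaev's identity plays in \cite{Lions}.

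Our results have two restrictions. First, they do not decide the solvability of \eqref{eq_NS} for $\phi\le1$, in particular for zero flux. By Theorem \ref{thm_sign}, solutions of the present kind do not exist in that range. Second, the a priori estimate uses that $\Sigma$ is connected. We also make no claim of uniqueness for a given $h_0$ or $m$.

Section \ref{sec_existence} contains the construction and the a priori estimate. The behavior at infinity, including Theorem \ref{thm_sign}, is studied in Section \ref{sec_infinity}. An estimate near the wall is proved in the appendix.

\section{Existence theory}\label{sec_existence}

\subsection{Reformulation of the equations}

We set $a^\perp=(-a_2,a_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. We denote by $B_r$ and $S_r$ the disk and the circle of radius $r$ centered at the origin, and we put $\Omega_r=\Omega\cap B_r$. We fix $R_0$ such that $K\subset B_{R_0/2}$. On a Jordan curve, $n$ is the exterior unit normal, $\tau=n^\perp$, and subscripts denote components. Unless stated otherwise, constants $C$ depend only on $K$ and $u^*$.

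In terms of the head pressure $\Phi=p+|u|^2/2$, the momentum equation reads
\begin{equation}\label{eq_head}
\nabla\Phi=\nabla^\perp\omega-\omega u^\perp .
\end{equation}
With $\LL=\Delta-u\cdot\nabla$ and $\LL^*=\Delta+u\cdot\nabla$, it gives
\[
\LL\omega=0,\qquad \LL\Phi=\omega^2 .
\]
Hence $\omega$ obeys the two-sided maximum principle and $\Phi$ the one-sided one. We also recall that smooth solutions are real analytic in the interior. Along a curve, \eqref{eq_head} becomes
\begin{equation}\label{eq_curve}
\partial_\tau\Phi=\partial_n\omega-\omega u_n,\qquad \partial_n\Phi=\omega u_\tau-\partial_\tau\omega .
\end{equation}
For any smooth vector field $X$, \eqref{eq_head} also yields
\begin{equation}\label{eq_X}
\dv(\Phi X+\omega X^\perp)=\Phi\dv X-\omega\curl X-\omega\,u^\perp\cdot X .
\end{equation}
Let $\ell$ be a Jordan curve surrounding $K$, and let $W$ be the region it encloses. Taking $X=u$ gives the energy identity
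\begin{equation}\label{eq_energy}
\int_{W\cap\Omega}\omega^2=\int_\ell(\omega u_\tau-\Phi u_n)-\int_\Sigma(\omega u_\tau-\Phi u_n).
\end{equation}
Now take $X=x^\perp$. Since $\omega=-\dv u^\perp$ and $\omega\,x\cdot u=\dv\big((X\cdot u)u-\frac12|u|^2X\big)$, the integral
\begin{equation}\label{eq_torque2}
\int_\ell\Big(\omega X_\tau-\Phi X_n-2u_\tau-(X\cdot u)u_n+\frac12|u|^2X_n\Big),\qquad X=x^\perp,
\end{equation}
does not depend on $\ell$. On a circle $S_r$ it reduces to \eqref{eq_torque}, so it equals $\M$.

\subsection{Level curves of the vorticity}

In this subsection $u$ is a smooth solution of the Navier--Stokes equations in $\overline{\Omega_R}$, with inward flux $2\pi\phi$ and $\phi\in\R$. We treat two situations at once:
\begin{itemize}
\item $R<\infty$, and $\omega$ equals a constant $\sigma\ge0$ on $S_R$;
\item $R=\infty$, $\sigma=0$, and $\omega\to0$ at infinity.
\end{itemize}
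In the first case we define $h$ by \eqref{eq_pass} with paths from $\Sigma$ to $S_R$. In the second case, ``containing $S_R$'' means containing a neighborhood of infinity. In both cases $h\ge\sigma$.

For $\sigma<c\le h$, let $O_c$ be the connected component of $\{\omega<c\}$ containing $S_R$. We set
\[
W_c=\overline{B_R}\setminus O_c,\qquad \A(c)=|W_c|,\qquad
\Gamma(c)=\int_\Sigma u_\tau+\int_{W_c\cap\Omega}\omega .
\]
When $R<\infty$ we use the same notation for $c=\sigma$, with $O_\sigma=\emptyset$. Note that $K\subset W_c$.

\begin{lemma}\label{lem_level}
Assume that $h>\sigma$. Then $\phi>0$, $\omega>\sigma$ in $O_h\setminus S_R$, and $O_c=O_h\cap\{\omega<c\}$. If $c\in(\sigma,h)$ is a regular value of $\omega$, then $\ell_c=O_h\cap\{\omega=c\}$ is a Jordan curve, it bounds $W_c$, and
\begin{equation}\label{eq_flux}
\int_{\ell_c}|\nabla\omega|=2\pi\phi\,c .
\end{equation}
The functions $\A$ and $\Gamma$ are locally absolutely continuous on $(\sigma,h]$, and continuous at $\sigma$ if $R<\infty$. Almost everywhere we have $\Gamma'=c\A'$ and
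\begin{equation}\label{eq_iso}
4\pi\A(c)\le|\ell_c|^2\le-2\pi\phi\,c\,\A'(c).
\end{equation}
In particular, $c^{2/\phi}\A(c)$ is nonincreasing. Finally, if $2\sigma<c\le h$, then
\begin{equation}\label{eq_radius}
|x|^2\le\pi\phi\,\A(c/2)\qquad\text{for all }x\in W_c .
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $h$, the set $O_h$ does not meet $\Sigma$, and $\omega=h$ on $\partial O_h\setminus S_R$. The strong maximum principle gives $\omega>\sigma$ in $O_h\setminus S_R$. Any component of $O_h\cap\{\omega<c\}$ other than $O_c$ would contain an interior minimum of $\omega$, so there is none.

Let $c$ be a regular value. Then $\ell_c$ is a nonempty finite union of Jordan curves. If one of them did not surround $K$, or if two of them did, they would bound a region of $\Omega_R$ where $\omega\equiv c$. Hence $\ell_c$ is a single curve surrounding $K$. Outside it we have $\omega<c$, so its exterior is $O_c$ and $\partial_n\omega=-|\nabla\omega|$ on $\ell_c$. Integrating the first identity of \eqref{eq_curve} over $\ell_c$ gives \eqref{eq_flux}. In particular $\phi>0$.

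Since $\omega$ is analytic and not constant, its critical set has measure zero. The coarea formula gives the stated regularity of $\A$ and $\Gamma$, together with $-\A'(c)=\int_{\ell_c}|\nabla\omega|^{-1}$ and $\Gamma'=c\A'$. Now \eqref{eq_iso} follows from the isoperimetric inequality, the Cauchy--Schwarz inequality and \eqref{eq_flux}.

Integrating \eqref{eq_iso} over $(c/2,c)$, we find $t$ in this interval with $|\ell_t|^2\le4\pi\phi\A(c/2)$. The set $W_t$ contains $W_c$ and the origin, and its diameter is at most $|\ell_t|/2$. This proves \eqref{eq_radius}.
\end{proof}

\subsection{The truncated problem}

Until the end of Section \ref{sec_existence} we assume that $\phi>1$, and we set
\[
\beta=\min(\phi,2)\in(1,2].
\]
For $R\ge R_0$ and $\sigma\ge0$ we consider smooth solutions of
\begin{equation}\label{eq_trunc}
\left\{
\begin{aligned}
&(u\cdot\nabla)u+\nabla p=\Delta u,\quad\dv u=0&&\text{in }\Omega_R,\\
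&u=u^*&&\text{on }\Sigma,\\
&u_r=-\phi/R,\quad\omega=\sigma&&\text{on }S_R ,
\end{aligned}
\right.
\end{equation}
and we write $D=\int_{\Omega_R}\omega^2$. Integrating $|\nabla u|^2=\omega^2-2\det\nabla u$ and using that $u_r$ is constant on $S_R$, we get
\begin{equation}\label{eq_korn}
\int_{\Omega_R}|\nabla u|^2+\int_0^{2\pi}|u(R,\theta)|^2\,d\theta=D+\int_\Sigma(u^*)^\perp\cdot\partial_\tau u^* .
\end{equation}
Evaluating \eqref{eq_torque} on $S_R$ gives
\begin{equation}\label{eq_top}
\M=2\sigma\A(\sigma)+(\phi-2)\,\Gamma(\sigma).
\end{equation}
Note also that $\sigma=0$ implies $h=0$. Otherwise Lemma \ref{lem_level} would give $h^{2/\phi}|K|\le c^{2/\phi}\pi R^2$ for all small $c>0$.

Theorem \ref{thm_main} is a consequence of three propositions. The first one controls the region outside $W_b$ by quantities attached to $W_b$. We write $\M^+=\max(\M,0)$.

\begin{proposition}\label{prop_outer}
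Let $u$ solve \eqref{eq_trunc} with $\sigma>0$, and let $b\in[\sigma,h]$. Then
\begin{equation}\label{eq_mono}
2b\,\A(b)\le(2-\phi)\,\Gamma(b)+\M .
\end{equation}
Set $Z=|2-\phi|\,|\Gamma(b)|+\M^+$. Then
\begin{equation}\label{eq_outerint}
\int_{O_b}\omega^2\le C\,bZ,\qquad(\phi-2)\int_{O_b}\omega\le Z .
\end{equation}
Moreover, there is a constant $C_0$ such that $L:=C_0\sqrt{Z/b}$ satisfies $L\ge R_0$, $W_b\subset\overline{B_L}$ and
\begin{equation}\label{eq_outerpt}
0<\omega(x)\le b\,(L/|x|)^\beta\qquad\text{for }L<|x|\le R .
\end{equation}
\end{proposition}

The second one is the a priori estimate. Its constants depend neither on $R$ nor on $\sigma$.

\begin{proposition}\label{prop_apriori}
Every solution of \eqref{eq_trunc} satisfies
\begin{equation}\label{eq_apriori}
D\le C(1+h\M^+),\qquad|\M|\le\varepsilon D+C_\varepsilon\quad\text{for all }\varepsilon>0 .
\end{equation}
If $\sigma=0$, then $D\le C$. This last bound remains true when $(u^*,\phi)$ is replaced by $(tu^*,t\phi)$, uniformly in $t\in[0,1]$.
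\end{proposition}

The third one identifies the behavior of the limit.

\begin{proposition}\label{prop_asymp}
Let $(u,p)$ be a smooth solution of the first three equations in \eqref{eq_NS}, with finite Dirichlet integral and $h(u)>0$. Assume that $\omega=O(|x|^{-\beta})$ and, if $\phi>2$, that $\omega\in L^1(\Omega)$. Then $u\to0$ at infinity, and the conclusions of Theorem \ref{thm_main} iii) hold.
\end{proposition}

Propositions \ref{prop_outer} and \ref{prop_apriori} are proved in Sections \ref{sec_outer} and \ref{sec_apriori}, and Proposition \ref{prop_asymp} in Section \ref{sec_asymp}. We first deduce the theorem from them.

\subsection{Proof of Theorem \ref{thm_main}}

\emph{Step 1: consequences of the estimates.}
By \eqref{eq_apriori}, a bound on $h$ gives a bound on $D$ and on $|\M|$, uniformly in $R$ and $\sigma$. Assume that $\sigma>0$. We have $|\Gamma(h)|\le C+\sqrt{D\A(h)}$, so \eqref{eq_mono} gives
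\begin{equation}\label{eq_hA}
h\,\A(h)\le C\big(1+\sqrt{D\A(h)}+\M^+\big).
\end{equation}
Since $\A(h)\ge|K|$, we get $h\le C(1+\sqrt D+\M^+)$. With \eqref{eq_apriori} this yields
\begin{equation}\label{eq_hM}
h\le C(1+\M^+).
\end{equation}
If $h$ stays in a compact subset of $(0,\infty)$, then \eqref{eq_hA} bounds $\A(h)$. In that case the numbers $Z$ and $L$ of Proposition \ref{prop_outer}, taken with $b=h$, are bounded as well.

\medskip
\emph{Step 2: solutions of the truncated problem.}
We use the continuation theorem of Leray and Schauder \cite{LS} in the following form. Let $Y$ be a Banach space, and let $F:[0,\infty)\times Y\to Y$ be continuous and compact on bounded sets. Assume that the fixed points of $F(0,\cdot)$ form a bounded set with nonzero total degree. Then $\{(\sigma,v):v=F(\sigma,v)\}$ contains an unbounded connected set which meets $\{0\}\times Y$.

Fix $R$ and take $Y=C^1(\overline{\Omega_R};\R^2)$. Let $u=F_t(\sigma,v)$ solve the Stokes system with force $-(v\cdot\nabla)v$ and with the boundary conditions of \eqref{eq_trunc} for the data $(tu^*,t\phi,\sigma)$. Its weak formulation is
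\[
\int_{\Omega_R}\curl u\,\curl w=\sigma\int_{S_R}w_\tau-\int_{\Omega_R}(v\cdot\nabla)v\cdot w ,
\]
for all solenoidal $w\in H^1(\Omega_R)$ which vanish on $\Sigma$ and are tangent to $S_R$. The left-hand side is coercive on this space, by the computation that gave \eqref{eq_korn}. The condition on $S_R$ is of Navier type. Elliptic regularity \cite{ADN} therefore shows that $F_t$ is continuous with values in $W^{2,q}$ for all $q<\infty$, and that its fixed points are smooth. By the usual bootstrap, a set of fixed points on which $\sigma$ and $D$ are bounded is bounded in $Y$.

By Proposition \ref{prop_apriori}, the fixed points of $F_t(0,\cdot)$ are bounded uniformly in $t\in[0,1]$. For $t=0$ the only one is $u=0$, by \eqref{eq_energy} and \eqref{eq_korn}. It has index $1$, because $F_0(0,\cdot)$ is quadratic. Hence $F_1(0,\cdot)$ has total degree $1$. We obtain an unbounded connected set $\mathcal C_R$ of solutions $(\sigma,u)$ of \eqref{eq_trunc} which meets $\{\sigma=0\}$.

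The functions $h$ and $\M$ are continuous on $\mathcal C_R$, and $h=0$ where $\sigma=0$. If $h$ were bounded on $\mathcal C_R$, then so would be $\sigma\le h$ and $D$, and $\mathcal C_R$ would be bounded. Thus $h$ takes every value $h_0>0$ on $\mathcal C_R$.

Let $m_0<\infty$ be the supremum of $\M$ over all solutions of \eqref{eq_trunc} with $h\le1$, for all $R$ and $\sigma$. By \eqref{eq_hM}, $\M$ is unbounded above on $\mathcal C_R$. It therefore takes every value $m>m_0$, and the corresponding solution has $1<h\le C(1+|m|)$.

\medskip
\emph{Step 3: the limit $R\to\infty$.}
For each $R$, let $u_R$ be a solution with $h(u_R)=h_0$ in case i), or with $\M(u_R)=m$ in case ii). Along a sequence $R\to\infty$ we may assume that $h_R:=h(u_R)\to h_\infty>0$. By Step 1 and \eqref{eq_korn}, the Dirichlet integrals of the $u_R$ are bounded. Moreover, there is $L$ independent of $R$ such that
\begin{equation}\label{eq_unif}
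0<\omega_R(x)\le h_R\,(L/|x|)^\beta\qquad\text{for }L<|x|\le R .
\end{equation}
If $\phi>2$, the integrals $\int_{L<|x|<R}\omega_R$ are bounded too.

By local regularity, a subsequence converges in $C^k(\overline{\Omega_\rho})$ for all $k$ and $\rho$. The limit $u$ is a smooth solution of the first three equations in \eqref{eq_NS}, with finite Dirichlet integral. It satisfies $0\le\omega\le h_\infty(L/|x|)^\beta$ for $|x|>L$, and $\omega\in L^1(\Omega)$ if $\phi>2$. Clearly $\M(u)=\lim\M(u_R)$.

Let $\tilde h$ be defined as in \eqref{eq_pass}, but with paths from $\Sigma$ to $S_{2L}$. Such a path can be continued radially, so \eqref{eq_unif} gives $\tilde h(u_R)\le h_R\le\max(\tilde h(u_R),2^{-\beta}h_R)$. Hence $\tilde h(u_R)=h_R$, and $\tilde h(u)=h_\infty$ by uniform convergence. The same radial continuation gives $h(u)=h_\infty$. Proposition \ref{prop_asymp} now applies to $u$, and the theorem is proved. \qed

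\subsection{Proof of Proposition \ref{prop_outer}}\label{sec_outer}

For $c\in[\sigma,h]$, set $\mathcal T(c)=(2-\phi)\Gamma(c)-2c\A(c)$. By \eqref{eq_top} we have $\mathcal T(\sigma)=-\M$. If $h>\sigma$, Lemma \ref{lem_level} gives
\[
\mathcal T'(c)=-\phi\,c\,\A'(c)-2\A(c)\ge0\qquad\text{for a.e. }c .
\]
Hence $\mathcal T\ge-\M$ on $[\sigma,h]$, which is \eqref{eq_mono}. It follows that, for $c\in[\sigma,b]$,
\begin{equation}\label{eq_N}
2c\,\A(c)\le(2-\phi)\int_{O_b\setminus O_c}\omega+Z .
\end{equation}
Taking $c=\sigma$ gives the second inequality in \eqref{eq_outerint}. Taking $c=b$ gives $s_1:=Z/b\ge2\A(b)\ge2|K|$.

By \eqref{eq_iso}, $\A$ is strictly decreasing on $[\sigma,b]$. Let $c(s)$ be its inverse, defined for $\A(b)\le s\le\pi R^2$, and set
\[
y(s)=Z+(2-\beta)\int_{\A(b)}^sc(t)\,dt .
\]
The last integral equals $\int_{O_b\setminus O_{c(s)}}\omega$, and $2-\phi\le2-\beta$. So \eqref{eq_N} gives $2s\,c(s)\le y(s)$, and hence $y'\le(2-\beta)y/(2s)$. If $s_1<\pi R^2$, then $y(s_1)\le Z+bs_1=2Z$, and thus $y(s)\le2Z(s/s_1)^{1-\beta/2}$ for $s\ge s_1$. In all cases we obtain
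\[
c(s)\le b\,\min\big(1,(s_1/s)^{\beta/2}\big).
\]
Since $\beta>1$, this yields $\int_{O_b}\omega^2=\int c(s)^2\,ds\le\frac{\beta}{\beta-1}\,bZ$. It also yields
\[
\A(c)\le s_1\,(b/c)^{2/\beta}\qquad\text{for }c\in[\sigma,b].
\]

Choose $C_0^2=\max(4\pi\phi,R_0^2/|K|)$, so that $L\ge R_0$. We claim that
\[
|x|\le L\,(b/c)^{1/\beta}\qquad\text{for all }c\in[\sigma,b]\text{ and }x\in W_c .
\]
If $c>2\sigma$, this follows from \eqref{eq_radius}. If $c\le2\sigma$, it follows from $\pi R^2=\A(\sigma)\le s_1(2b/c)^{2/\beta}$. The case $c=b$ of the claim gives $W_b\subset\overline{B_L}$, and the case $c=\sigma$ gives $R\le L(b/\sigma)^{1/\beta}$.

Finally, let $L<|x|\le R$. Then $c=b(L/|x|)^\beta$ lies in $[\sigma,b)$, and the claim shows that $x\in O_{c'}$ for every $c'\in(c,b]$. Hence $\sigma\le\omega(x)\le c$, which is \eqref{eq_outerpt}. \qed

\subsection{Proof of Proposition \ref{prop_apriori}}\label{sec_apriori}

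The boundary datum enters only through the next lemma, which is proved in Appendix \ref{app_wall}.

\begin{lemma}\label{lem_wall}
For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Let $(u,p)$ be a smooth solution of the Navier--Stokes equations in $\overline{\Omega_{R_0}}$, with $u=tu^*$ on $\Sigma$ and $t\in[0,1]$. Let $E\ge1+\int_{\Omega_{R_0}}|\nabla u|^2$. Then there is a smooth Jordan curve $\Sigma'\subset\Omega_{R_0}$ surrounding $K$ such that, after adding a constant to $p$,
\[
\max_{\Sigma'}|\Phi|+\Big(\int_{\Sigma'}|u|\Big)^2+\Big|\int_\Sigma(\omega u_\tau-\Phi u_n)\Big|+|\M|\le\varepsilon E+C_\varepsilon .
\]
\end{lemma}

By \eqref{eq_korn} we may take $E=D+C$. This already gives the second inequality in \eqref{eq_apriori}. We denote by $\Omega'$ the ring between $\Sigma'$ and $S_R$.

Assume first that $\sigma=0$, with the data $(tu^*,t\phi)$. By \eqref{eq_curve}, $\partial_n\Phi=0$ on $S_R$. Since $\LL\Phi\ge0$, Hopf's lemma shows that $\Phi\le\max_{\Sigma'}\Phi$ in $\Omega'$. The identity \eqref{eq_energy} with $\ell=S_R$ then gives $D\le(2\pi\phi+1)(\varepsilon E+C_\varepsilon)$. Choosing $\varepsilon$ small, we get $D\le C$.

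For $\sigma>0$ we argue by contradiction. If the first inequality in \eqref{eq_apriori} fails, there is a sequence of solutions, with varying $R$ and $\sigma$, along which
\[
D\to\infty,\qquad h\M^+=o(D).
\]
We omit the index of the sequence. Letting $\varepsilon$ tend to $0$ slowly in Lemma \ref{lem_wall}, we obtain
\begin{equation}\label{eq_wall}
\max_{\Sigma'}|\Phi|=o(D),\qquad\int_{\Sigma'}|u|=o(\sqrt D),\qquad\int_\Sigma(\omega u_\tau-\Phi u_n)=o(D).
\end{equation}
Let $b$ be defined as in \eqref{eq_pass}, with paths in $\overline{\Omega'}$ from $\Sigma'$ to $S_R$. Then $\sigma\le b\le h$, and $O_b$ lies outside $\Sigma'$. We set
\[
P=b\,\Gamma(b),\qquad Q=b^2\A(b),\qquad D_b=\int_{W_b\cap\Omega}\omega^2 .
\]
We have $b\le C\sqrt Q$, because $\A(b)\ge|K|$. The Cauchy--Schwarz inequality and \eqref{eq_mono} therefore give
\begin{equation}\label{eq_PQ}
|P|\le(C+\sqrt{D_b})\sqrt Q,\qquad2Q\le(2-\phi)P+o(D).
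\end{equation}
The key point is the following energy inequality for the core $W_b$.

\begin{lemma}\label{lem_core}
Along the sequence, $D_b\le P+o(D)$.
\end{lemma}

Let us see why this ends the proof. The lemma gives $P\ge-o(D)$. Together with \eqref{eq_PQ} it also gives
\[
P\le\tfrac12D_b+\tfrac12Q+o(D)\le\tfrac12P+\tfrac12Q+o(D),
\]
so that $P\le Q+o(D)$. If $\phi\le2$, we insert this upper bound in the second inequality of \eqref{eq_PQ} and find $\phi\,Q\le o(D)$. If $\phi>2$, we insert the lower bound and find $2Q\le o(D)$. In both cases $Q$, $P$ and $D_b$ are $o(D)$. By \eqref{eq_outerint},
\[
D-D_b\le C\,bZ\le C(|P|+h\M^+)=o(D).
\]
Thus $D=o(D)$, a contradiction. \qed

\begin{proof}[Proof of Lemma \ref{lem_core}]
\emph{Step 1: size of the core.}
From \eqref{eq_PQ} we get $Q=O(D)$, $P=O(D)$ and $b=O(\sqrt D)$. Hence $bZ=O(D)$, and the radius $L$ of Proposition \ref{prop_outer} satisfies $bL=O(\sqrt D)$.

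Let $\bar u(r)$ be the mean of $u$ over $S_r$. A computation in polar coordinates gives $\bar u'(r)=\frac1{2\pi}\int_0^{2\pi}\omega\,e_\theta\,d\theta$, see \cite{GW}. Put $\rho=\min(L,R)$. By \eqref{eq_korn} and \eqref{eq_outerpt}, and because $\beta>1$,
\[
|\bar u(\rho)|\le|\bar u(R)|+C\,bL=O(\sqrt D).
\]
We extend $u$ to $K$ by a fixed extension of $u^*$ and apply Poincar\'e's inequality in $B_\rho$. Since $W_b\subset\overline{B_\rho}$, this gives the first of the two bounds
\begin{equation}\label{eq_size}
\int_{W_b\cap\Omega}|u|^2=O\Big(\frac{D^2}{b^2}\Big),\qquad
\int_{W_b\cap\Omega}|\omega|\le\frac{\sqrt{DQ}}{b}=O\Big(\frac Db\Big).
\end{equation}
The second one is the Cauchy--Schwarz inequality. By \eqref{eq_wall} we also have
\[
\kappa:=\max_{\Sigma'}|\Phi|+2b\int_{\Sigma'}|u|=o(D).
\]
We fix $\eta\in(0,1)$ and go far enough in the sequence to have $\kappa\le\eta D/2$.

\medskip
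\emph{Step 2: the energy supplied by the suction.}
Choose a smooth function $G\ge0$ with $t-2\eta D\le G(t)\le(t-\eta D)^+$. The function $\xi=G(\Phi)$ vanishes near $\Sigma'$. We define the continuous function
\[
H(c)=\int_{\Omega'}(\omega-c)^+\,\LL^*\xi .
\]
If $c>\sigma$ is a regular value of $\omega$, then Green's formula and $\LL\omega=0$ give
\begin{equation}\label{eq_H}
H(c)=\int_{\Omega'\cap\{\omega=c\}}\xi\,|\nabla\omega| .
\end{equation}
We claim that
\begin{equation}\label{eq_DH}
D_b\le P+4\pi\phi\,\eta D+H(b)/b+o(D).
\end{equation}

Suppose that $b>\sigma$, and let $c\in(\sigma,b)$ be a regular value. The curve $\ell_c$ lies in $\Omega'$. We multiply the first identity of \eqref{eq_curve} by $\Phi$ and integrate over $\ell_c$. Using $\Phi\le2\eta D+\xi$, \eqref{eq_flux} and \eqref{eq_H}, we get
\[
-\int_{\ell_c}\Phi u_n=\frac1c\int_{\ell_c}\Phi\,|\nabla\omega|\le4\pi\phi\,\eta D+\frac{H(c)}c .
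\]
Moreover $\int_{\ell_c}\omega u_\tau=c\,\Gamma(c)$. We insert both relations in \eqref{eq_energy} and let $c\uparrow b$. This gives \eqref{eq_DH}.

Suppose now that $b=\sigma$. We have
\[
-\int_{S_R}\Phi u_n\le4\pi\phi\,\eta D+\frac\phi R\int_{S_R}\xi .
\]
We multiply the first identity of \eqref{eq_curve} by $\xi=G(\Phi)$ and integrate over $S_R$. With Green's formula this yields
\[
\frac{\sigma\phi}R\int_{S_R}\xi=-\int_{S_R}\xi\,\partial_n\omega=\int_{\Omega'}(\omega-\sigma)\,\LL^*\xi
=H(\sigma)-\int_{\Omega'}(\sigma-\omega)^+\LL^*\xi .
\]
The last integral is nonnegative. Indeed, it is the limit, as $c\uparrow\sigma$ through regular values, of $\int_{\Omega'}(c-\omega)^+\LL^*\xi=\int_{\Omega'\cap\{\omega=c\}}\xi|\nabla\omega|$. So \eqref{eq_DH} follows from \eqref{eq_energy} with $\ell=S_R$.

\medskip
\emph{Step 3: a pointwise bound above the pass level.}
Let $c\in(b,2b)$ be a regular value both of $\omega$ and of $\omega|_{\Sigma'}$, and set $V=\Omega'\cap\{\omega>c\}$. Then $V\subset W_b$, and $\overline V$ does not meet $S_R$. Since $c>b$, there is a simple arc $\Lambda$ crossing $\Omega'$ from $\Sigma'$ to $S_R$ on which $\omega<c$. The set $\overline{\Omega'}\setminus\Lambda$ contains $\overline V$ and is simply connected. It therefore carries a stream function $\psi$, with
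\[
\nabla\psi=u^\perp,\qquad-\Delta\psi=\omega .
\]
We normalize it so that $0\le\psi\le\int_{\Sigma'}|u|$ on $\Sigma'\setminus\Lambda$. We introduce
\[
\Xi=\Phi+c\,\psi,\qquad\gamma=\Phi+\omega\psi=\Xi+(\omega-c)\psi .
\]
By \eqref{eq_head},
\[
\nabla\Xi=\nabla^\perp\omega-(\omega-c)\nabla\psi,\qquad\nabla\gamma=\nabla^\perp\omega+\psi\nabla\omega .
\]

The set $\Omega'\cap\{\omega=c\}$ contains no closed curve. Such a curve could not surround $K$, since it misses $\Lambda$, and it could not bound a disk in $\Omega'$, by the maximum principle. So this set consists of arcs with both ends on $\Sigma'$. On each arc, $\nabla\Xi=\nabla^\perp\omega$ is tangent and does not vanish, and hence $\Xi$ is monotone. As $|\Xi|\le\kappa$ on $\Sigma'\setminus\Lambda$, we conclude that
\begin{equation}\label{eq_Xi}
|\Xi|\le\kappa\qquad\text{on }\partial V .
\end{equation}
In $V$ we have $\LL\Xi=\omega(\omega-c)\ge0$. Hence $\Xi\le\kappa$ in $V$.

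Next, $\Delta\gamma=(u^\perp+\psi u)\cdot\nabla\omega$ and $\nabla\omega=(\psi\nabla\gamma-\nabla^\perp\gamma)/(1+\psi^2)$. Thus $\gamma$ obeys the two-sided maximum principle. On $\partial V$ we have $(\omega-c)\psi\ge0$, because either $\omega=c$, or $\omega\ge c$ and $\psi\ge0$. So $\gamma\ge-\kappa$ on $\partial V$, and therefore in $V$. Subtracting the bounds on $\gamma$ and $\Xi$, we obtain
\begin{equation}\label{eq_finger}
(\omega-c)\,\psi\ge-2\kappa\qquad\text{in }V .
\end{equation}

\medskip
\emph{Step 4: estimate of $H(b)$.}
Let $c$ be as in Step 3, and put $s=\eta D/(4c)$. Choose a smooth function $g$ which vanishes on $[-s,\infty)$, and whose second derivative is supported in $[-2s,-s]$, has integral $1$, and satisfies $0\le g''\le2/s$. Then $|g'|\le1$ and $g(t)\ge(-t-2s)^+$. On $\Omega'\cap\{\omega=c\}$, \eqref{eq_Xi} gives
\[
\xi\le(\Phi-\eta D)^+\le(\kappa-\eta D-c\psi)^+\le c\,g(\psi).
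\]
The function $g(\psi)$ vanishes near $\overline V\cap\Sigma'$, and $u\cdot\nabla g(\psi)=0$. By \eqref{eq_H} and Green's formula in $V$,
\[
\frac{H(c)}c\le\int_{\Omega'\cap\{\omega=c\}}g(\psi)\,|\nabla\omega|
=\int_V(\omega-c)\big(g''(\psi)|u|^2-g'(\psi)\,\omega\big).
\]
The last integrand vanishes unless $\psi\le-s$. Where $\psi\le-s$, \eqref{eq_finger} gives $\omega-c\le2\kappa/s$. Using \eqref{eq_size} and $c<2b$, we find
\[
\frac{H(c)}c\le\frac{2\kappa}s\int_{W_b\cap\Omega}\Big(\frac2s|u|^2+|\omega|\Big)\le\frac{C\kappa}{\eta^2},
\]
where $C$ is independent of $c$, of $\eta$ and of the index of the sequence. Letting $c\downarrow b$ gives $H(b)/b\le C\kappa/\eta^2=o(D)$. Since $\eta$ is arbitrary, the lemma follows from \eqref{eq_DH}.
\end{proof}

\section{Behavior at infinity}\label{sec_infinity}

In this section we use Lemma \ref{lem_level} with $R=\infty$, and constants may depend on the solution.

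\subsection{Proof of Theorem \ref{thm_sign}}

If $\omega$ has no zero on a closed curve surrounding $K$, then after a reflection it is positive there, and $h>0$. So it suffices to treat the case $h>0$.

The field $u$ is bounded and $\omega\in L^2(\Omega)$. Local estimates for $\LL\omega=0$ then show that $\omega\to0$ at infinity. By Lemma \ref{lem_level}, $\phi>0$ and $\A(c)\ge|K|(h/c)^{2/\phi}$. On the other hand,
\[
\int_0^h2c\,\big(\A(c)-\A(h)\big)\,dc=\int_{O_h}\omega^2<\infty .
\]
Hence $c^{1-2/\phi}$ is integrable near $0$, which means that $\phi>1$. Chebyshev's inequality also gives $\A(c)\le Cc^{-2}$.

Fix a smooth function $f:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0<c<h/2$, let $\zeta=f(\omega/c)$ in $O_h$ and $\zeta=1$ in $W_h$. This function is smooth, it is supported in $W_c$, and it equals $1$ near $\Sigma$. In $O_h$ we have $\LL\zeta=c^{-2}f''(\omega/c)|\nabla\omega|^2$. By the coarea formula and \eqref{eq_flux},
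\[
\int_\Omega|\LL\zeta|=2\pi\phi\int_1^2|f''(t)|\,t\,dt\le C .
\]
Integration by parts gives $\int_\Omega x\,\LL\zeta=\int_\Omega\zeta u+\int_\Sigma x\,u_n$. Using \eqref{eq_radius}, we deduce that
\[
\Big|\int_\Omega\zeta u\Big|\le C\sqrt{\A(c/2)} .
\]
As $c\to0$ we have $\int_\Omega\zeta\ge\A(2c)-|K|\to\infty$, and therefore $\int_\Omega\zeta u=(u_\infty+o(1))\int_\Omega\zeta$.

Suppose that $u_\infty\ne0$. Then $\A(2c)^2\le C_1\A(c/2)$ for small $c$. The numbers $a_j=\A(4^{-j})/C_1$ tend to infinity and satisfy $a_{j+1}\ge a_j^2$ for large $j$. This contradicts the bound $a_j\le C\,16^j$. Hence $u_\infty=0$. \qed

\subsection{Proof of Proposition \ref{prop_asymp}}\label{sec_asymp}

\emph{Step 1: the limit of $u$.}
The field $u+\phi x/|x|^2$ has zero flux, so it extends to a smooth solenoidal field on $\R^2$. Let $\tilde\omega$ be the curl of this extension. It coincides with $\omega$ in $\Omega$, so $|\tilde\omega|\le C(1+|x|)^{-\beta}$ with $\beta>1$. The Biot--Savart integral of $\tilde\omega$ converges, tends to $0$ at infinity, and has a square integrable gradient. The difference between the extension and this integral is harmonic with a square integrable gradient, hence constant. So $u$ has a limit at infinity, and this limit is $0$ by Theorem \ref{thm_sign}. Therefore
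\begin{equation}\label{eq_BS}
u(x)=-\phi\,\frac x{|x|^2}+\frac1{2\pi}\int_{\R^2}\frac{(x-y)^\perp}{|x-y|^2}\,\tilde\omega(y)\,dy\qquad\text{in }\Omega .
\end{equation}

\medskip
\emph{Step 2: the bound $\omega=O(r^{-\phi})$.}
For $\phi\le2$ this is an assumption, so let $\phi>2$. Since $\omega\in L^1(\Omega)$, we have $c\A(c)\to0$ as $c\to0$. For large $x$, we apply \eqref{eq_radius} with $c=\omega(x)$ and obtain $\omega=o(r^{-2})$. Set $2\pi\mu=\int\tilde\omega$. We split the integral in \eqref{eq_BS} into the regions $|y|<|x|/2$, $|y-x|<|x|/2$ and the rest. This gives $u=u_{ref}[\phi,\mu]+o(1/r)$, and in particular $ru_r\to-\phi$.

For any $q>0$ we have
\[
\LL r^{-q}=q\,r^{-q-2}(q+ru_r).
\]
Let $0<\delta<\min(1,\phi-2)$. The function $r^{-2-\delta}$ is a supersolution for large $r$, so $\omega=O(r^{-2-\delta})$ by comparison. The same splitting of \eqref{eq_BS} now gives
\begin{equation}\label{eq_ref}
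u=u_{ref}[\phi,\mu]+O(r^{-1-\delta}).
\end{equation}
Thus $\phi+ru_r=O(r^{-\delta})$, and $r^{-\phi}-r^{-\phi-\delta/2}$ is a positive supersolution for large $r$. We conclude that $\omega=O(r^{-\phi})$. Letting $r\to\infty$ in \eqref{eq_torque} also gives $\M=2\pi(\phi-2)\mu$.

\medskip
\emph{Step 3: the limit of $r^\phi\omega$.}
By Step 2, $W_c$ lies in a disk of radius $Cc^{-1/\phi}$. The monotone quantity $c^{2/\phi}\A(c)$ is therefore bounded, and there is $\lambda>0$ such that
\begin{equation}\label{eq_lambda}
c^{2/\phi}\A(c)\to\pi\lambda^{2/\phi}\qquad\text{as }c\to0 .
\end{equation}
Fix a regular value $c_1\in(0,h)$. For a regular value $c<c_1$, let $U$ be the ring between $\ell_{c_1}$ and $\ell_c$, and put $T=\ln(c_1/c)$. Then
\[
\int_U|\nabla\ln\omega|^2=2\pi\phi\,T,\qquad
\int_U\nabla\ln\omega\cdot\nabla\ln r=-2\pi T,\qquad
\int_U\frac1{r^2}\le\frac{2\pi}\phi\,T+C .
\]
The first relation follows from \eqref{eq_flux}, the second from the harmonicity of $\ln r$, and the third from the bound on $W_c$. For $z=\ln(r^\phi\omega)$ the terms in $T$ cancel, and $\int_U|\nabla z|^2\le C$. Letting $c\to0$, we see that $\nabla z$ is square integrable near infinity.

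Let $\eta>0$. For large $r$ we can therefore find two circles, with radii in $(re^{-\eta},r)$ and $(r,re^\eta)$, and a radial segment joining them, along which the total variation of $z$ is at most $\eta$. The oscillation of $\ln\omega$ on the union of the two circles is then at most $(1+2\phi)\eta$. By the maximum principle, the same bound holds on $S_r$. Hence the numbers $c_-=\min_{S_r}\omega$ and $c_+=\max_{S_r}\omega$ satisfy $c_+/c_-\to1$ as $r\to\infty$.

For $c<c_-$ we have $B_r\subset W_c$. For $c>c_+$ we have $W_c\subset B_r$, by the maximum principle. Thus $\A(c_+)\le\pi r^2\le\A(c_-)$. Together with \eqref{eq_lambda}, this proves that $r^\phi\omega\to\lambda$ uniformly in $\theta$.

\medskip
\emph{Step 4: the velocity.}
For $\phi>2$, the expansion \eqref{eq_asymp} is \eqref{eq_ref}. For $\phi\le2$ we insert $\tilde\omega=\lambda|y|^{-\phi}\mathbf 1_{|y|>1}+o(|y|^{-\phi})$ in \eqref{eq_BS}. The radial part produces the field $\lambda r^{-1}\big(\int_1^rt^{1-\phi}dt\big)e_\theta$, which gives the leading term in \eqref{eq_asymp}. The integral $\int_{|y|>1}|x-y|^{-1}|y|^{-\phi}\,dy$ is $O(r^{1-\phi})$ for $\phi<2$, and $O(r^{-1}\ln r)$ for $\phi=2$. The remainder therefore has the stated size. \qed

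\appendix

\section{Proof of Lemma \ref{lem_wall}}\label{app_wall}

Let $d$ be the distance to $K$. Fix $\delta_0>0$ such that $\{0\le d\le2\delta_0\}$ is a tubular neighborhood of $\Sigma$ in $\overline\Omega$ contained in $B_{R_0}$. Let $N\ge1$ be an integer. The layers $T=\{\delta<d<2\delta\}$, with $\delta=2^{-j}\delta_0$ and $N\le j<2N$, are pairwise disjoint. So we may choose one of them such that
\[
\int_T\omega^2\le 2E/N .
\]
Integrating along the normals from $\Sigma$, where $u=tu^*$, we obtain
\begin{equation}\label{eq_layer}
\|u\|_{L^2(0<d<2\delta)}\le C(1+\delta\sqrt E),\qquad
\int_{\{d=s\}}|u|\le C(1+\sqrt{\delta E})\quad\text{for }0<s\le2\delta .
\end{equation}
We also have $\|u\|_{L^4(\Omega_{R_0})}\le C\sqrt E$.

\medskip
\emph{The gradient of the vorticity.}
Let $\chi\in C_c^\infty(\Omega_{R_0})$ be equal to $1$ on $T$, and set $J=\|\nabla(\chi\omega)\|_{L^2}$. We multiply $\LL\omega=0$ by $\chi^2\omega$ and use Ladyzhenskaya's inequality $\|w\|_{L^4}^2\le C\|w\|_{L^2}\|\nabla w\|_{L^2}$. This gives
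\[
J^2=\int\omega^2|\nabla\chi|^2+\int\omega^2\chi\,u\cdot\nabla\chi
\le C_NE+C_N\|\omega\|_{L^2}\|\chi\omega\|_{L^4}\|u\|_{L^4}
\le C_N\big(E+E^{5/4}J^{1/2}\big).
\]
Hence $\|\nabla\omega\|_{L^2(T)}\le J\le C_NE^{5/6}$.

\medskip
\emph{The head pressure.}
By \eqref{eq_head} and the preceding bounds,
\[
\frac1\delta\int_T|\nabla\Phi|\le\frac1\delta\int_T|\nabla\omega|+\frac1\delta\|\omega\|_{L^2(T)}\|u\|_{L^2(T)}
\le\frac{CE}{\sqrt N}+C_NE^{5/6}=:\vartheta .
\]
So there is a curve $\Sigma'=\{d=s\}\subset T$ with $\int_{\Sigma'}|\nabla\Phi|\le\vartheta$. We normalize $p$ so that $\Phi$ vanishes at one point of $\Sigma'$. Integrating first along $\Sigma'$ and then along the normals, we get
\begin{equation}\label{eq_PhiT}
\max_{\Sigma'}|\Phi|\le\vartheta,\qquad\frac1\delta\int_T|\Phi|\le C\vartheta .
\end{equation}

\medskip
\emph{The boundary integrals.}
Let $A$ be a fixed smooth solenoidal field on $\{0\le d\le2\delta_0\}$. Let $\chi_0$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We integrate \eqref{eq_X} with $X=\chi_0(d/\delta)A$ and obtain
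\[
\int_\Sigma(\omega A_\tau-\Phi A_n)=\int_\Omega\big(\Phi\dv X-\omega\curl X-\omega\,u^\perp\cdot X\big).
\]
Here $|X|\le C$, and $\dv X$ is supported in $\overline T$ and bounded by $C/\delta$. By \eqref{eq_layer} and \eqref{eq_PhiT},
\[
\Big|\int_\Sigma(\omega A_\tau-\Phi A_n)\Big|\le C\vartheta+C_N\sqrt E+C\delta E .
\]
We apply this estimate to two fields. The first is a solenoidal extension of $u^*$, which exists because $u^*+\phi x/|x|^2$ has zero flux. After multiplication by $t$, this bounds $\int_\Sigma(\omega u_\tau-\Phi u_n)$. The second is $A=x^\perp$. This bounds $\M$, by \eqref{eq_torque2} with $\ell=\Sigma$, since the remaining terms of that formula depend only on $tu^*$.

Recall that $\delta\le2^{-N}\delta_0$. Each of the four quantities in the lemma is thus at most $CE/\sqrt N+C_NE^{5/6}$. We conclude by choosing $N$ large and applying Young's inequality. \qed

\end{document}
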